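\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PP}{\mathbb P}
\newcommand{\Sp}{\mathbb S}
\newcommand{\BB}{\mathbb B}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\U}{\mathcal U}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\res}{{\restriction}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\ran}{\operatorname{ran}}

\title{There may be neither P-points nor Q-points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If ZFC is consistent, then so is ZFC together with the statement that there are
no P-points and no Q-points. Our model has no rapid ultrafilters, and its
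continuum can be $\aleph_3$, the least possible value, or arbitrarily large.
We also obtain models without P-points in which the dominating number is
arbitrarily large. The main tool is a ccc, $\omega^\omega$-bounding substitute
for the countable support product, built from a generic system of Markov chains.
\end{abstract}

\section{Introduction}

All ultrafilters are nonprincipal ultrafilters on $\omega$. An ultrafilter $\U$
is a \emph{P-point} if every countable subfamily of $\U$ has a
pseudointersection in $\U$. It is a \emph{Q-point} if every finite-to-one
function on $\omega$ is injective on a set in $\U$. It is \emph{rapid} if for
every increasing $h\in\omega^\omega$ there is $X\in\U$ with $|X\cap h(n)|\le n$
for all $n$. Every Q-point is rapid.

\paragraph{Known results.}
Shelah proved that there may be no P-points \cite{Wi,Sh}. Miller proved that
there are no rapid ultrafilters in the Laver and Miller models
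\cite{Mi80,Mi84}. Whether P-points and Q-points can be absent simultaneously is
a long-standing problem; see \cite{Mi80,HvM}.

The basic obstacle is that $\fd=\fc$ yields a P-point (Ketonen \cite{Ke}), while
$\fd=\aleph_1$ yields a Q-point (Mathias \cite{Ma}). A model with neither must
satisfy $\aleph_1<\fd<\fc$, which the usual countable support iterations cannot
achieve. Each half of the problem is known separately with large continuum.
Judah and Shelah \cite{JS} obtained such models without rapid ultrafilters.
Chodounsk\'y and Guzm\'an \cite{CG} showed that there are no P-points after a
large side-by-side product of Silver forcing; a short proof is given in
\cite{CGV}. To my knowledge, all previously known models without P-points
satisfy $\fd=\aleph_1$, and therefore contain Q-points.

\paragraph{The new result.}
We solve the problem, without large cardinals.

\begin{theorem}\label{main}
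Assume GCH and let $\lambda\ge\aleph_2$ be regular. Each of the following holds
in a cardinal-preserving forcing extension.
\begin{enumerate}
\item[(A)] There are no P-points and no rapid ultrafilters, hence no Q-points.
Moreover $\fd=\aleph_2$ and $\fc=\lambda^+$.
\item[(B)] There are no P-points, $\fd=\lambda$ and $\fc=\lambda^+$.
\end{enumerate}
\end{theorem}

In particular, the classical theorem that $\fc\le\aleph_2$ implies the existence
of a P-point or a Q-point is optimal.

\paragraph{Method.}
The starting point is Zapletal's study of side-by-side products of proper
forcings \cite{Za}. One cannot simply force with the Silver product over the
Miller model, because this collapses $\aleph_2$. Zapletal's asymmetric product
theorem \cite[Theorem 1.9]{Za} suggests taking both factors from the ground
model: one that keeps the ground model reals nonmeager, and one that admits a
fusion with finite rounds. Our first factor is the Miller iteration. Our second
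factor is $\sigma$-closed. It adds a coherent system of measure classes on the
countable subproducts of a large product space. We then force with the Baire
sets modulo the resulting null ideal.

This last forcing adds $\lambda^+$ sequences of finite partitions of $\omega$.
Any two sequences are correlated on certain long intervals. The correlations are
designed so that a P-point cannot diagonalize all the sequences when only
$\lambda$ rates of diagonalization are available. On the other hand, each real
is read from a single probability space, and this excludes rapid ultrafilters.
The main work is to prove that the algebra is ccc.

Several ideas are borrowed. Choosing a ground model branch through a countable
tree of fusion plays comes from \cite[Lemma 6.1]{Za}. The use of modular sums to
destroy P-points is related to the arguments in \cite{Sh,CG,CGV}. The
bookkeeping in Lemma~\ref{sealing} uses halving, a device from creature forcing
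(see \cite{KS}). Section~\ref{sec:rapid} adapts arguments of Miller and of Judah
and Shelah \cite{Mi80,Mi84,JS}. Algebras whose small subalgebras are measure
algebras were constructed for a different purpose in \cite{FV}.

Throughout, ``almost all'' integers means all but finitely many, and logarithms
are to base $2$.

\section{The first factor}\label{sec:first}

Let $V\models\mathrm{GCH}$, let $\lambda\ge\aleph_2$ be regular, and put
$\kappa=\lambda^+$. For (A), let $\PP$ be the countable support iteration of
Miller forcing of length $\omega_2$. For (B), let $\PP$ add $\lambda$ Cohen
reals. Let $G$ be $\PP$-generic and put $W=V[G]$. We use the following standard
facts; see \cite[Chapters 6 and 7]{BJ} and \cite[Section 11]{Bl}.

\begin{enumerate}
\item[(P1)] $\PP$ is proper and $\aleph_2$-cc, and has a dense subset of size at
most $\lambda$. So there is in $V$ a set $\mathcal N$ of at most $\lambda$ names
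which represents all reals of $W$. The forcing makes $\fd=\aleph_2$ in case (A)
and $\fd=\lambda$ in case (B).
\item[(P2)] $V\cap\omega^\omega$ is nonmeager in $W$.
\item[(P3)] In a cardinal-preserving $\sigma$-closed extension of $V$, the
forcing $\PP$ is dense in the forcing with the same definition. In particular it
remains proper and $\aleph_2$-cc there.
\end{enumerate}

For the Miller iteration, (P3) holds because the hereditarily countable
conditions are dense, and they and their order are unchanged when no countable
sequences are added. Equivalently, one can use the presentation of the iteration
by Borel sets on countable supports \cite[Section 5.1]{ZaFI}.

We also use the theorem of Erd\H os, Hajnal and Rado \cite{EHR} that
$2^\lambda=\lambda^+=\kappa$ implies $\kappa\nrightarrow[\kappa]^2_\kappa$. That
is, the pairs from $\kappa$ can be coloured with $\kappa$ colours so that every
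subset of size $\kappa$ contains a pair of every colour.

\section{A system of Markov chains}

\subsection{Variables and rules}

Call the members of $\kappa$ \emph{vertices} and the members of $[\kappa]^2$
\emph{edges}. Let $\Gamma$ be the disjoint union of these two sets. Its members
are called \emph{elements}. We use a fast-growing sequence of integers $K_n$,
defined below. A \emph{column} is a pair $(k,z)$ with $k\in\omega$ and $z<K_k$.
The \emph{variables of time $n$} are:
\begin{itemize}
\item the \emph{coin} $c(n)=(c_0(n),c_1(n))$, a pair of binary strings of length
$n$;
\item for each edge $a$, a number $z_a(n)<K_n$;
\item for each vertex $\xi$ and each column $(k,z)$ with $k<n$, a residue
$x_\xi(n;k,z)\in\ZZ/2^k\ZZ$.
\end{itemize}
The ranges of the variables of time $<n$ involve only $K_k$ for $k<n$. We can
therefore choose recursively an increasing sequence of integers $C_n\ge n+1$,
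such that there are at most $C_n$ assignments to the variables of time $<n$ of
the coin and any given $n$ elements, and put
\[
L_n=2^{nC_n},\qquad K_n=2^{2L_n+n}.
\]
For $s\subseteq\Gamma$, let $\Omega_s$ be the compact space of assignments to
all variables of the coin and of the elements of $s$. We identify a subset of
$\Omega_s$ with its preimage in $\Omega_{s'}$ when $s\subseteq s'$. The uniform
product measure on coin sequences is denoted by $\Leb$.

For $\sigma\in\Gamma^\omega$, a \emph{$\sigma$-rule} is a sequence of
\emph{items} $(k_j,l_j,m_j,e_j,\varphi_j)$, $j\in\omega$, such that:
\begin{itemize}
\item $k_j<l_j<m_j\le k_{j+1}$, $\ e_j\le k_j$, and $e_j\to\infty$;
\item $\varphi_j:\Omega_{\ran\sigma}\to\{0,1\}^{e_j}$ depends on finitely many
variables, all of time $<k_j$.
\end{itemize}
Item $j$ \emph{starts} at $k_j$. It \emph{crosses} $n$ if $k_j<n<m_j$, and it is
\emph{active} at $n$ if $l_j<n<m_j$. It is \emph{triggered} by an assignment $y$
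if, in that assignment,
\[
c_0(k_j)\res e_j=\varphi_j(y).
\]
Given $\sigma$, a $\sigma$-rule is coded by a real, by referring to $\sigma(i)$
through the index $i$.

In $V$ we have $|\Gamma^\omega\times\mathcal N|=\kappa$. Fix there a colouring
\begin{equation}\label{colouring}
a\longmapsto(\sigma_a,\dot\rho_a)\in\Gamma^\omega\times\mathcal N
\end{equation}
of the edges which takes every colour on every set of $\kappa$ vertices. In $W$,
the \emph{rule of $a$} is the $\sigma_a$-rule coded by $\dot\rho_a^G$. If this
real is not such a code, then $a$ has no items.

A set $s\subseteq\Gamma$ is \emph{closed} if an edge belongs to $s$ exactly when
both its endpoints do, and $\ran\sigma_a\subseteq s$ for every edge $a\in s$. In
$V$, every countable set is contained in a countable closed set.

\subsection{Schedules and their measures}

\begin{definition}
A \emph{schedule} on a countable set $s\subseteq\Gamma$ is a function $d\in V$
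assigning to each $v\in s$:
\begin{itemize}
\item a \emph{birth time} $\beta(v)\in\omega$, where $\beta$ is finite-to-one;
\item a \emph{stem}, which is an assignment to the variables of $v$ of time
$<\beta(v)$;
\item if $v$ is an edge, a finite set of \emph{permits}. A permit is a pair
$(u,m)$, where $u$ is a finite initial segment of a coin sequence and
$\beta(v)\le|u|<m$.
\end{itemize}
Writing $[u]$ for the set of coin sequences extending $u$, put
\begin{align*}
N_d(n)&=1+|\{v\in s:\beta(v)\le n\}|,\\
S_d(n)&=\bigcup\{[u]:(u,m)\text{ is a permit of an edge of $s$, and }|u|<n<m\}.
\end{align*}
\end{definition}

Schedules do not depend on $G$. The measures defined next do, and we work in $W$
for the rest of this section.

Let $d$ be a schedule on a closed set $s$. Item $j$ of an edge
$a=\{\xi,\eta\}\in s$ is \emph{enabled} if
$k_j\ge\beta(a),\beta(\xi),\beta(\eta)$ and at least one of the following holds:
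\begin{itemize}
\item $e_j\ge K_{\beta(a)}$, in which case the item is enabled \emph{by
default};
\item $(c\res k_j,m_j)$ is a permit of $a$.
\end{itemize}
The item \emph{runs} if it is enabled and triggered. Its \emph{column} is
$(k_j,z_a(k_j))$. All this is determined by the variables of $\Omega_s$ of time
at most $k_j$.

An \emph{$n$-past} for $d$ is an assignment to the variables of $\Omega_s$ of
time $<n$ which agrees with the stem of every $v$ with $\beta(v)\ge n$. There
are finitely many $n$-pasts, and at most $C_n$ if $N_d(n)\le n$. An $n$-past is
\emph{calm} if no running item crosses $n$.

Given an $n$-past, choose the variables of time $n$ as follows. All the uniform
choices are independent.
\begin{enumerate}
\item An element with $\beta(v)>n$ follows its stem.
\item The coin, and $z_a(n)$ for each edge with $\beta(a)\le n$, are chosen
uniformly.
\item For each column $(k,z)$ with $k<n$, form a graph on the vertices born by
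time $n$. Its edges are those which have a running item with this column that is
active at $n$. For each connected component choose one uniform element of
$\ZZ/2^k\ZZ$, and use it as $x_\xi(n;k,z)$ for all $\xi$ in the component.
\end{enumerate}
The result is an $(n+1)$-past. Starting from a past $w$ and iterating gives a
Borel probability measure $\mu_{d,w}$ on $\Omega_s$. Conditioning it on a longer
past $w'$ of positive probability gives $\mu_{d,w'}$.

A Borel set is \emph{$d$-null} if it is $\mu_{d,w}$-null for every past $w$. By
conditioning, it suffices to check this for all sufficiently long pasts.

\begin{lemma}\label{finitechange}
Two schedules on the same closed set which differ at finitely many elements have
the same null sets.
\end{lemma}

\begin{proof}
For large $n$ they have the same $n$-pasts. Changing the data of one edge
affects the enabling of only finitely many items, since $k_j,e_j\to\infty$ and
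the sets of permits are finite. Changing the birth time of a vertex affects only
items which start before a fixed time and belong to edges born before that time.
There are finitely many of these. So the transitions agree at all large times.
\end{proof}

A \emph{collision} occurs at time $k$ if $z_a(k)=z_{a'}(k)$ for two distinct
edges born by time $k$.

\begin{lemma}\label{restriction}
Let $d\subseteq d'$ be schedules on closed sets $s\subseteq s'$. Suppose that
$\log N_{d'}(k)\le L_k$ for almost all $k$.
\begin{enumerate}
\item[(a)] Under every $\mu_{d',w}$, almost surely there are only finitely many
collisions.
\item[(b)] Every $d$-null set is $d'$-null.
\item[(c)] If $\log N_{d'}(k)\le L_k$ for all $k\ge n$, and $w$ is a calm
$n$-past for $d'$, then for every Borel $B\subseteq\Omega_s$,
\[
\mu_{d',w}(B)\le\mu_{d,w\res s}(B)+2^{1-n}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $k$ is at least the length of $w$ and the bound holds at $k$, then a
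collision at time $k$ has probability at most $N_{d'}(k)^2/K_k\le2^{-k}$. The
Borel--Cantelli lemma gives (a).

Say that a \emph{clash} occurs at time $m$ if two distinct edges of $s'$ have
running items with the same column that are active at $m$. This is determined by
the $m$-past. It requires a collision at the common starting time of the two
items. Let $R_n$ be the event that there is no clash at any time $\ge n$.

Suppose there is no clash at time $m$. Then each graph in step 3 has at most one
edge. Since $s$ is closed, an edge outside $s$ has at most one endpoint in $s$,
and the items of edges in $s$ run under $d'$ exactly when they run under $d$.
Hence the $d'$-transition at time $m$, restricted to $s$, is the $d$-transition.

Let $w$ be any $n$-past for $d'$. By induction on $m\ge n$, the
$\mu_{d',w}$-probability of having no clash in $[n,m)$ and a given $m$-past on
$s$ is at most the $\mu_{d,w\res s}$-probability of that $m$-past. Both
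processes on $s$ live on the branches of the finitely branching tree of pasts.
By regularity,
\begin{equation}\label{domination}
\mu_{d',w}(R_n\cap B)\le\mu_{d,w\res s}(B)
\qquad\text{for all Borel }B\subseteq\Omega_s.
\end{equation}

Each collision causes only finitely many clashes. So by (a), almost surely some
$R_m$ holds. Conditioning on $m$-pasts and applying \eqref{domination} proves
(b). For (c), calmness implies that a running item active at a time $\ge n$
starts at a time $\ge n$. Thus $R_n$ fails with probability at most
$\sum_{k\ge n}2^{-k}=2^{1-n}$.
\end{proof}

\section{The second factor}

\begin{definition}
The forcing $\Sp$ is defined in $V$. A condition is a pair $p=(d_p,b_p)$, where
$d_p$ is a schedule on a countable closed set $s_p$, and $b_p$ is a real
sequence with $0\le b_p(n)\le L_n$. We write $N_p$, $S_p$, $\mu_{p,w}$ and
``$p$-null'' for the notions associated with $d_p$. The \emph{slack} of $p$ is
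\[
g_p(n)=b_p(n)-\log N_p(n).
\]
We require:
\begin{enumerate}
\item[(S1)] $\liminf_n N_p(n)/n=0$;
\item[(S2)] for every $i$, $\ g_p(n)\ge2^{iC_n}$ for almost all $n$;
\item[(S3)] $\Leb(S_p(n))\to0$.
\end{enumerate}
Put $q\le p$ if $s_q\supseteq s_p$, $\ d_q(v)=d_p(v)$ for all but finitely many
$v\in s_p$, and $b_q(n)\le b_p(n)$ for almost all $n$.
\end{definition}

The empty schedule with $b(n)=L_n$ is the weakest condition. A \emph{finite
modification} of $p$ changes the schedule at finitely many elements and $b_p$ at
finitely many places. It is again a condition, equivalent to $p$ in this
preorder. So if $q\le p$, we can always arrange $d_q\supseteq d_p$ by a finite
modification of $q$. By Lemmas~\ref{finitechange} and \ref{restriction},
\begin{equation}\label{monotone}
q\le p\quad\Longrightarrow\quad\text{every $p$-null set is $q$-null.}
\end{equation}

\begin{lemma}\label{calm}
In $W$, let $p\in\Sp$, let $w$ be a past for $p$, and put $\mu=\mu_{p,w}$. The
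$\mu$-probability that the $n$-past is calm tends to $1$. If $n$ exceeds the
length of $w$, this event is independent of $c_1(n-1)$.
\end{lemma}

\begin{proof}
Under $\mu$, the law of the coin is $\Leb$ conditioned on a fixed cylinder. If an
item enabled by a permit crosses $n$, then $c\in S_p(n)$. By (S3), the
probability of this tends to $0$.

Only finitely many enabled items start before the end of $w$, so we may ignore
them. Any later item is triggered with probability $2^{-e_j}$. At most one item
of a given edge $a$ crosses $n$. Hence the probability that a running item of
$a$, enabled by default, crosses $n$ is at most $2^{-K_{\beta(a)}}$, and it
tends to $0$ as $n\to\infty$. For almost all $k$, at most $K_k$ edges are born
at $k$. So $\sum_a2^{-K_{\beta(a)}}<\infty$, and dominated convergence proves
the first assertion.

Finally, calmness of the $n$-past depends only on the $(n-1)$-past and on
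$c_0(n-1)$.
\end{proof}

\subsection{Fusion and the chain condition}

In this subsection we work in $V$. Write $q\le_np$ if $d_q\supseteq d_p$, every
element of $s_q\setminus s_p$ has birth time at least $n$, and $b_q\le b_p$
everywhere, with equality below $n$. In this case the functions $N$, $S$ and $g$
of the two conditions agree below $n$. Also, restriction to $s_p$ is a bijection
between their $n$-pasts.

Call $p$ \emph{$(i,n)$-safe} if
\[
g_p(k)\ge2^{iC_k}\quad\text{and}\quad\Leb(S_p(k))\le2^{-i}
\qquad\text{for all }k\ge n.
\]
For fixed $p$ and $i$, this holds for all large $n$.

Put $i(t)=\lfloor\log(t+4)\rfloor$. For $i\ge2$, the $2^i$ consecutive numbers
$t$ with $i(t)=i$ form \emph{round $i$}. A \emph{fusion sequence} is a sequence
$p_0,n_0,p_1,n_1,\dots$ with $n_0<n_1<\cdots$ such that, for all $t$,
\[
N_{p_t}(n_t)\le n_t/i(t),\qquad p_{t+1}\le_{n_t}p_t,\qquad
p_{t+1}\text{ is $(i(t)-2,n_t)$-safe}.
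\]

\begin{lemma}\label{fusion}
Every fusion sequence has a limit $p^*\in\Sp$ with $p^*\le_{n_t}p_t$ for all
$t$.
\end{lemma}

\begin{proof}
Take the union of the schedules and the pointwise limit of the $b_{p_t}$. We
have $N_{p^*}(n_t-1)\le n_t/i(t)$, which gives (S1). On $[n_t,n_{t+1})$, the
functions $g$ and $S$ of $p^*$ are those of $p_{t+1}$. This gives (S2) and (S3).
\end{proof}

Suppose $d_q\supseteq d_p$. To \emph{postpone the new elements of $q$ to $n$},
take each $v\in s_q\setminus s_p$ with $\beta(v)<n$, change its birth time to
$n$, give it a new stem, and delete its permits $(u,m)$ with $|u|<n$. This is a
finite modification. It leaves $N_q(k)$ unchanged for $k\ge n$, and it does not
enlarge any $S_q(k)$.

\begin{lemma}\label{Sbasic}
$\Sp$ is $\sigma$-closed. For $\theta\in\{\aleph_2,\kappa\}$, among any $\theta$
conditions there are $\theta$ pairwise compatible ones. For each countable
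$s\subseteq\Gamma$, the conditions $p$ with $s\subseteq s_p$ are dense.
\end{lemma}

\begin{proof}
Let $q_0\ge q_1\ge\cdots$. We construct a fusion sequence in which $p_t$ is a
finite modification of $q_t$, starting with $p_0=q_0$. Given $p_t$, first
arrange $d_{q_{t+1}}\supseteq d_{p_t}$. By (S1), choose a large $n_t$ such that
$N_{p_t}(n_t)\le n_t/i(t)$, the condition $q_{t+1}$ is $(i(t),n_t)$-safe, and
$b_{q_{t+1}}\le b_{p_t}$ from $n_t$ on. Postpone the new elements to $n_t$, and
use $b_{p_t}$ below $n_t$. This gives $p_{t+1}$. The limit is a lower bound for
the $q_t$.

Countably many elements can be added to any schedule, with distinct birth times
among $1,4,9,\dots$, arbitrary stems and no permits. This increases $N(n)$ by at
most $\sqrt n$, so it preserves (S1)--(S3). The density assertion follows.

Given $\theta$ conditions, use GCH and the $\Delta$-system lemma to find
$\theta$ of them whose domains form a $\Delta$-system, whose schedules agree on
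the root, and which have the same functions $N$ and $b$. The union of two such
schedules, together with the common $b$, satisfies (S1)--(S3): the function $N$
at most doubles, and the sets $S(n)$ are united. Enlarge its domain to a closed
set as above.
\end{proof}

\subsection{The algebra}

Let $H$ be $\Sp$-generic over $W$. Then $W[H]=V[H][G]$ has the same cardinals as
$V$, by Lemma~\ref{Sbasic} and (P3). Since $\PP$ is proper in $V[H]$, and $V[H]$
has no new countable subsets of $V$, we have the following.
\begin{itemize}
\item Every real of $W[H]$ has a countable $\PP$-name, and therefore lies in
$W$.
\item Every countable subset of $\Gamma$ in $W[H]$ is contained in $s_p$ for
some $p\in H$.
\item Every countable subset of $H$ in $W[H]$ is contained in a countable subset
of $H$ that belongs to $V$. By $\sigma$-closure and genericity, it has a lower
bound in $H$.
\end{itemize}

\begin{lemma}\label{colours}
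In $W[H]$, the colouring \eqref{colouring} still takes every colour on every set
of $\kappa$ vertices.
\end{lemma}

\begin{proof}
Suppose $r\in\PP\times\Sp$ forces $\dot X\in[\kappa]^\kappa$. For $\kappa$ many
$\xi$, choose $r_\xi\le r$ forcing $\xi\in\dot X$. By (P1) and
Lemma~\ref{Sbasic}, we may assume that these conditions are pairwise compatible.
Choose two indices that form an edge of the desired colour, and take a common
extension of their conditions.
\end{proof}

In $W[H]$, every Baire subset of $\Omega_\Gamma$ is a Borel subset of some
$\Omega_{s_p}$ with $p\in H$, and is coded in $W$. Let $\mathcal I$ consist of
the Baire sets which are $p$-null for some $p\in H$. By \eqref{monotone} and the
observations above, $\mathcal I$ is a proper $\sigma$-ideal. Define
\[
\BB=\operatorname{Baire}(\Omega_\Gamma)/\mathcal I.
\]
Our final model is a $\BB$-generic extension of $W[H]$.

\section{The algebra is ccc}

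\begin{theorem}\label{ccc}
In $W[H]$, the algebra $\BB$ is ccc.
\end{theorem}

Suppose not. Since $\mathcal I$ is a $\sigma$-ideal, an antichain of size
$\aleph_1$ has pairwise disjoint representatives. Work in $W$, and fix
$p_0\in\Sp$ forcing that $\langle\dot E_\gamma:\gamma<\omega_1\rangle$ is a
sequence of pairwise disjoint Baire sets outside $\mathcal I$.

The idea is as follows. At a suitable time $n$ a condition has at most $C_n$
pasts. We extend it so that, given each of certain pasts, some $E_\gamma$ becomes
likely whenever this is possible. No other $E_\gamma$ can later become likely
given the same past. To preserve (S3) we treat only a small fraction of the coin
values at each such time, and we compensate by repeating the step.

For $2\le i<n$, let $O(i,n)$ be the set of coin sequences in which $c_1(n-1)$
begins with $i$ zeros. It has measure $2^{-i}$. An \emph{$(i,n)$-challenge} to a
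condition $p$ is a tuple $(q,\gamma,E,w)$ such that:
\begin{enumerate}
\item[(C1)] $q\le p$, $\ d_q\supseteq d_p$, and $\log N_q(k)\le b_p(k)$ for all
$k\ge n$;
\item[(C2)] $E\subseteq\Omega_{s_q}$ is Borel and $q\Vdash\dot E_\gamma=E$;
\item[(C3)] $w$ is a calm $n$-past for $q$, its coin part $u$ satisfies
$[u]\subseteq O(i,n)$, and $\mu_{q,w}(E)>3/4$.
\end{enumerate}
We call $\gamma$ the \emph{index} of the challenge.

\begin{lemma}[Sealing]\label{sealing}
Let $2\le i<n$. Suppose that $p\le p_0$ is $(i,n)$-safe and $N_p(n)\le n$. Then
there is an $(i-2,n)$-safe $p'\le_np$ such that the $(i,n)$-challenges to $p'$
have only finitely many indices.
\end{lemma}

\begin{proof}
We construct conditions $p=p^0\ge_np^1\ge_n\cdots$ and distinct ordinals
$\gamma_0,\gamma_1,\dots$, maintaining
\begin{equation}\label{slack}
g_{p^r}(k)\ge2^{iC_k-r}\qquad(k\ge n).
\end{equation}
Given $p^r$, obtain a condition $\hat p^r\le_np^r$ by lowering $b_{p^r}(k)$ by
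$g_{p^r}(k)/2$ for every $k\ge n$. If every challenge to $\hat p^r$ has its
index among $\gamma_0,\dots,\gamma_{r-1}$, stop and put $p'=\hat p^r$.

Otherwise choose a challenge $(q_r,\gamma_r,E_r,w_r)$ to $\hat p^r$ with a new
index. Let $u_r$ be the coin part of $w_r$, and call the elements of
$s_{q_r}\setminus s_{p^r}$ \emph{new}. We obtain $p^{r+1}$ from $q_r$ by four
finite modifications.

\begin{enumerate}
\item Postpone the new elements to $n$, taking the new stems from $w_r$.

\item This may destroy the default enabling of some items that start at or after
$n$. There are finitely many such items, since they belong to postponed edges
and have $e_j<K_n$. For each of them, give its edge all the permits $(u,m_j)$
with $|u|=k_j$ and $u\supseteq u_r$.

\item Choose $n'\ge n$ such that $\Leb(S_{q_r}(k))\le2^{-i}/C_n$ for all
$k\ge n'$. From the new edges, delete all permits $(u,m)$ with $|u|<n'$ and
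$u\not\supseteq u_r$. Only the finitely many edges born before $n'$ are
affected.

\item Choose $n''\ge n$ such that $b_{q_r}(k)\le b_{p^r}(k)$ and
$g_{q_r}(k)\ge2^{iC_k}$ for all $k\ge n''$. Let $b_{p^{r+1}}$ equal $b_{p^r}$
below $n''$ and $b_{q_r}$ from $n''$ on.
\end{enumerate}

Then $p^{r+1}$ is equivalent to $q_r$, and $p^{r+1}\le_np^r$. For
$n\le k<n''$, condition (C1) gives
\[
g_{p^{r+1}}(k)=b_{p^r}(k)-\log N_{q_r}(k)
\ge b_{p^r}(k)-b_{\hat p^r}(k)=g_{p^r}(k)/2.
\]
So \eqref{slack} is maintained.

By the first modification, $w_r$ is an $n$-past for $p^{r+1}$. We claim that
\begin{equation}\label{same}
\mu_{p^{r+1},w_r}=\mu_{q_r,w_r}.
\end{equation}
At times $\ge n$, the two schedules have the same unborn elements, with the same
stems. An item starting before $n$ which is enabled under $p^{r+1}$ belongs to
an edge of $s_{p^r}$, and so it is also enabled under $q_r$. Hence $w_r$ is calm
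for both schedules. Finally, for coin sequences extending $u_r$, the two
schedules enable exactly the same items starting at or after $n$. Thus all
transitions after $w_r$ agree, which proves \eqref{same}.

\medskip\noindent
\emph{The construction stops at some $r\le C_n$.}
It suffices to show that the $n$-pasts $w_r\res s_p$ are distinct. Suppose that
$r<r'$ and $w_r\res s_p=w_{r'}\res s_p$. We have
$d_{q_{r'}}\supseteq d_{p^{r+1}}$, and an $n$-past for $p^{r+1}$ is determined by
its restriction to $s_p$. Therefore $w_{r'}\res s_{p^{r+1}}=w_r$. By (C1),
$\log N_{q_{r'}}(k)\le L_k$ for all $k\ge n$. So Lemma~\ref{restriction}(c) and
\eqref{same} give, for the complement $E_r^c$,
\[
\mu_{q_{r'},w_{r'}}(E_r^c)\le\mu_{q_r,w_r}(E_r^c)+2^{1-n}<\tfrac12.
\]
As $\mu_{q_{r'},w_{r'}}(E_{r'})>3/4$, the sets $E_r$ and $E_{r'}$ intersect. But
$q_{r'}\le q_r\le p_0$, so $q_{r'}$ forces them to be disjoint. This is a
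contradiction.

\medskip\noindent
\emph{The condition $p'$ is $(i-2,n)$-safe.}
For $k\ge n$, \eqref{slack} gives
\[
g_{p'}(k)\ge2^{iC_k-C_n-1}\ge2^{(i-2)C_k}.
\]
Consider a permit $(u,m)$ of an edge added at step $r$. Either $u\supseteq u_r$,
and then $[u]\subseteq O(i,n)$, or it is a permit of $q_r$ with $|u|\ge n'$. The
permits of the second kind contribute to $S_{p'}(k)$ only when $k>n'$, and then
they contribute a set of measure at most $2^{-i}/C_n$. Hence, for $k\ge n$,
\[
\Leb(S_{p'}(k))\le\Leb(S_p(k))+\Leb(O(i,n))+C_n\cdot\frac{2^{-i}}{C_n}
\le3\cdot2^{-i}\le2^{-(i-2)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ccc}]
The sealing operation is defined in $W$, whereas a fusion sequence must belong
to $V$. We use (P2) to reconcile the two.

Fix in $W$ a function $(p,i,n)\mapsto p'$ as in Lemma~\ref{sealing}. By
properness, there is a countable set $\mathcal A\subseteq\Sp$ in $V$ which
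contains $p_0$ and is closed under this function. Let $\mathcal T\in V$ be the
tree of finite sequences $(p_0,n_0,\dots,n_{t-1},p_t)$ which use conditions from
$\mathcal A$ and satisfy the requirements on a fusion sequence. Call step $t$
\emph{sealed} if Lemma~\ref{sealing} applies to $(p_t,i(t),n_t)$ and $p_{t+1}$
is its chosen output.

By (S1)--(S3), every node of $\mathcal T$ can be extended by a sealed step, with
infinitely many choices of $n_t$. Hence $\mathcal T$ is isomorphic in $V$ to
$\omega^{<\omega}$. In $W$, the branches in which infinitely many rounds consist
entirely of sealed steps form a dense $G_\delta$ set. By (P2), one such branch
belongs to $V$. Let $p^*\in\Sp$ be its limit.

Choose $\gamma<\omega_1$ which is not the index of an $(i(t),n_t)$-challenge to
$p_{t+1}$ for any sealed step $t$. Only countably many ordinals are excluded.
Choose $q\le p^*$ and a Borel set $E\subseteq\Omega_{s_q}$ with
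$q\Vdash\dot E_\gamma=E$. We may assume that $d_q\supseteq d_{p^*}$.

The set $E$ is not $q$-null. By L\'evy's zero--one law, there is a past $w_*$
such that $\mu=\mu_{q,w_*}$ satisfies $\mu(E)>0.99$. By the maximal inequality
for nonnegative martingales, the event
\begin{equation}\label{likely}
\mu(E\mid\text{the $n$-past})>3/4\quad\text{for all $n$ beyond the length of }w_*
\end{equation}
fails with probability at most $0.04$.

Choose an entirely sealed round $i$ so late that every $t$ in it satisfies:
\begin{itemize}
\item $n_t$ exceeds the length of $w_*$;
\item $\log N_q(k)\le b_q(k)\le b_{p^*}(k)\le b_{p_{t+1}}(k)$ for all
$k\ge n_t$;
\item the $n_t$-past fails to be calm with $\mu$-probability less than $0.1$.
\end{itemize}
The last requirement can be met by Lemma~\ref{calm}.

The $2^i$ events $O(i,n_t)$ of this round are independent, and each has
probability $2^{-i}$. At least one occurs with probability at least
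$1-1/e>0.6$. By the independence in Lemma~\ref{calm}, the probability that, for
some $t$ in the round, $O(i,n_t)$ occurs and the $n_t$-past is not calm is at
most $2^i\cdot2^{-i}\cdot0.1=0.1$.

Since $0.6>0.1+0.04$, with positive probability \eqref{likely} holds and, for
some $t$ in the round, $O(i,n_t)$ occurs and the $n_t$-past is calm. So there
are such a $t$ and an $n_t$-past $w$ satisfying (C3). Then $(q,\gamma,E,w)$ is an
$(i,n_t)$-challenge to $p_{t+1}$. This contradicts the choice of $\gamma$.
\end{proof}

From now on we work in $W[H]$. The algebra $\BB$ is complete and preserves
cardinals. It adds a generic assignment $\dot y$ to all the variables, and the
Boolean value of ``$\dot y\in B$'' is the class of $B$. In particular, if
$p\in H$, then a Borel property which holds almost surely under every
$\mu_{p,w}$ is forced to hold of $\dot y$.

For $p\in H$, let $\nu_p$ be a convex combination, with positive coefficients,
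of the countably many measures $\mu_{p,w}$. Its null sets are exactly the
$p$-null sets.

\begin{lemma}\label{reading}
Let $\langle\tau_k:k\in\omega\rangle$ be $\BB$-names for members of a fixed
countable set.
\begin{enumerate}
\item[(a)] There are $p\in H$ and Borel functions $F_k$ on $\Omega_{s_p}$ such
that $\Vdash\tau_k=F_k(\dot y)$ for all $k$.
\item[(b)] There are functions $\psi_k$ on $\Omega_{s_p}$, each depending on
finitely many variables, such that it is forced that $\tau_k=\psi_k(\dot y)$ for
almost all $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $k$, represent the Boolean values of the possible values of $\tau_k$ by
a partition into Baire sets. All these sets are supported by one $s_p$. This
gives (a). For (b), choose $\psi_k$ with $\nu_p(F_k\ne\psi_k)<2^{-k}$ and apply
the Borel--Cantelli lemma.
\end{proof}

Each $\psi_k$ has finite range, so $\BB$ is $\omega^\omega$-bounding. Being also
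ccc, it preserves the value of $\fd$. By (P3), that value in $W[H]$ is
$\aleph_2$ in case (A) and $\lambda$ in case (B).

Counting names gives $\fc\le\kappa$ in the final model. No item with column
$(n-1,0)$ is active at $n$. Hence, for distinct vertices $\xi,\eta$ and large
$n$, the values $x_\xi(n;n-1,0)$ and $x_\eta(n;n-1,0)$ are independent and
uniform given the $n$-past. The $\kappa$ reals $x_\xi$ are therefore forced to
be distinct, and $\fc=\kappa$.

\section{There are no P-points}

\begin{proposition}\label{noP}
$\BB$ forces that there are no P-points.
\end{proposition}

\begin{proof}
Suppose that a condition $B_0\in\BB$ forces that $\dot\U$ is a P-point.

\medskip\noindent
\emph{Step 1: a rate of convergence for each vertex.}
For a vertex $\xi$, a column $(k,z)$ and $n>k$, put
\[
\Sigma_\xi(n;k,z)=\sum_{k<m\le n}x_\xi(m;k,z)\in\ZZ/2^k\ZZ.
\]
In the extension, each of these functions of $n$ is constant on a set in $\U$.
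Since $\U$ is a P-point, there is $X_\xi\in\U$ on which each of the countably
many functions $\Sigma_\xi(\,\cdot\,;k,z)$ is eventually constant.

Apply Lemma~\ref{reading}(b), letting $\tau_k$ list the eventual values for
$z<K_k$, together with a bound beyond which they are attained on $X_\xi$. We
obtain $f_\xi\in\omega^\omega$ with $f_\xi(k)>k$, and functions
$\psi_{\xi,k,z}$ into $\ZZ/2^k\ZZ$, each depending on finitely many variables of
time $<f_\xi(k)$, such that $B_0$ forces that, for almost all $k$,
\begin{equation}\label{limit}
\Sigma_\xi(n;k,z)=\psi_{\xi,k,z}(\dot y)
\qquad\text{whenever }z<K_k,\ n\in\dot X_\xi,\ n\ge f_\xi(k).
\end{equation}
There are at most $\lambda$ reals in $W[H]$. So there are a function $f$ and a
set $Z$ of $\kappa$ vertices such that $f_\xi=f$ for all $\xi\in Z$.

\medskip\noindent
\emph{Step 2: a rule whose triggered intervals form a set in $\U$.}
Choose integers $r_0<r_1<\cdots$ with $r_{i+1}>f(r_i)$. After possibly deleting
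$r_0$ and reindexing, some $B_1\le B_0$ forces $\bigcup_jI_j\in\dot\U$, where
$I_j=[r_{2j+1},r_{2j+2})$. Put
\[
k_j=r_{2j},\qquad l_j=r_{2j+1}-1,\qquad m_j=r_{2j+2}.
\]
Then $I_j=(l_j,m_j)$ and $l_j\ge f(k_j)>k_j$.

In an extension containing $B_1$, there is a unique $\varrho\in2^\omega$ such
that, for every $e\in\omega$,
\[
\bigcup\{I_j:k_j\ge e\text{ and }c_0(k_j)\res e=\varrho\res e\}\in\U.
\]
Let $Y\in\U$ be a pseudointersection of these sets, with
$Y\subseteq\bigcup_jI_j$. For each $e$, all but finitely many $j$ with
$Y\cap I_j\ne\emptyset$ satisfy $c_0(k_j)\res e=\varrho\res e$.

Apply Lemma~\ref{reading}(b) to the pairs consisting of $\varrho\res e$ and a
bound on the exceptional $j$. We obtain a nonempty countable set $s\in V$, a
strictly increasing $h\in\omega^\omega$, and functions
$\chi_e:\Omega_s\to\{0,1\}^e$, each depending on finitely many variables of time
$<h(e)$, such that $B_1$ forces that, for almost all $e$,
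\[
j\ge h(e)\ \text{ and }\ \dot Y\cap I_j\ne\emptyset
\quad\Longrightarrow\quad c_0(k_j)\res e=\chi_e(\dot y).
\]
Let $e_j$ be the largest $e$ with $h(e)\le j$, and put $\varphi_j=\chi_{e_j}$. If
there is no such $e$, let $e_j=0$ and let $\varphi_j$ be constant. Fix an
enumeration $\sigma\in V$ of $s$. Since $j\le k_j$, we have defined a
$\sigma$-rule. Moreover, $B_1$ forces that
\begin{equation}\label{triggered}
\text{for almost all $j$, if $\dot Y\cap I_j\ne\emptyset$, then item $j$ is
triggered.}
\end{equation}

The code of this rule belongs to $W$, so it has a name in $\mathcal N$. By
Lemma~\ref{colours}, it is the rule of an edge $a=\{\xi,\eta\}$ with
$\xi,\eta\in Z$.

\medskip\noindent
\emph{Step 3: the contradiction.}
Choose $p\in H$ such that $s_p$ contains $a$ and supports all the functions
$\psi_{\xi,k,z}$ and $\psi_{\eta,k,z}$. Fix any measure $\mu_{p,w}$. Put
$z_j=z_a(k_j)$ and
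\[
\Delta_j(n)=\Sigma_\xi(n;k_j,z_j)-\Sigma_\eta(n;k_j,z_j),\qquad
\delta_j=\psi_{\xi,k_j,z_j}-\psi_{\eta,k_j,z_j}.
\]
Almost all items of $a$ are enabled by default. If such an item $j$ is
triggered, then $\xi$ and $\eta$ receive equal values in its column at every
time in $I_j$. Thus, for almost all triggered $j$,
\begin{equation}\label{constant}
\Delta_j(n)=\Delta_j(l_j)\qquad(n\in I_j).
\end{equation}

Now let $j$ be large and condition on the $l_j$-past. This past determines
$\delta_j$, since $l_j\ge f(k_j)>k_j$. It also determines whether there was a
collision at $k_j$. If there was none, then no edge other than $a$ has a running
item with column $(k_j,z_j)$, and the item of $a$ is not yet active at $l_j$. In
that case $x_\xi(l_j;k_j,z_j)$ and $x_\eta(l_j;k_j,z_j)$ are independent and
uniform. Therefore
\[
\mu_{p,w}\bigl(\text{no collision at $k_j$, and }\Delta_j(l_j)=\delta_j\bigr)
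\le2^{-k_j}.
\]
By the Borel--Cantelli lemma and Lemma~\ref{restriction}(a), almost surely
$\Delta_j(l_j)\ne\delta_j$ for almost all $j$. Since $w$ was arbitrary, this and
\eqref{constant} show that it is forced that
\[
\Delta_j(n)\ne\delta_j\qquad
\text{for almost all triggered $j$ and all $n\in I_j$.}
\]
On the other hand, by \eqref{limit}, $B_0$ forces that $\Delta_j(n)=\delta_j$
for almost all $j$ and all $n\in I_j\cap\dot X_\xi\cap\dot X_\eta$. In view of
\eqref{triggered}, $B_1$ forces that $\dot X_\xi\cap\dot X_\eta\cap\dot Y$ is
finite. But it also forces all three sets to belong to $\dot\U$, a
contradiction.
\end{proof}

This proves part (B) of Theorem~\ref{main}.

\section{There are no rapid ultrafilters}\label{sec:rapid}

Now let $\PP$ be the Miller iteration. By (P3), $W[H]$ is the Miller model over
$V[H]$, which satisfies CH. We need a weighted form of Miller's theorem.

\begin{lemma}\label{weights}
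In the Miller model, for every ultrafilter $\mathcal V$ there is an increasing
$h\in\omega^\omega$ with the following property. If $\pi:\omega\to[0,1]$
satisfies $\sum_{k<h(n)}\pi(k)\le n$ for all $n$, then
$\sum_{k\in A}\pi(k)<\infty$ for some $A\in\mathcal V$.
\end{lemma}

\begin{proof}
Write $M_\alpha$ for the intermediate models of the iteration. By the usual
reflection argument, using the $\aleph_2$-cc and CH in these models, there is
$\alpha<\omega_2$ with
$\mathcal V_\alpha=\mathcal V\cap M_\alpha\in M_\alpha$. Let $h$ be the next
Miller real, viewed as a strictly increasing sequence, and put $h(-1)=0$.

Given $\pi$, round each $\pi(k)$ up to a multiple of $2^{-k}$. Then
$\pi\res h(n)$ has sum at most $n+2$ and ranges over a finite set known in
$M_{\alpha+1}$. The rest of the iteration has the Laver property over
$M_{\alpha+1}$ (see \cite{BJ}). So in $M_{\alpha+1}$ there is a sequence whose
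$n$th term is a set of at most $2^n$ such candidates for $\pi\res h(n)$, one of
which is correct. On $[h(n-1),h(n))$ take the pointwise maximum of these
candidates. This gives $\pi'\ge\pi$ in $M_{\alpha+1}$ such that
\begin{equation}\label{mass}
\pi'(k)\in2^{-k}\ZZ\cap[0,1],\qquad
\sum_{h(n-1)\le k<h(n)}\pi'(k)\le2^n(n+2).
\end{equation}

Work in $M_\alpha$, and let a Miller tree $T$ force \eqref{mass} for a name
$\dot\pi'$. By density, it suffices to find $T'\le T$ and
$A\in\mathcal V_\alpha$ such that $T'$ forces
$\sum_{k\in A}\dot\pi'(k)<\infty$. We may assume that the stem of $T$ is nonempty
and that every splitting node splits infinitely. By the \emph{successors} of a
splitting node we mean the next splitting nodes above it. Write $T_u$ for the
set of nodes comparable with $u$.

A name with finitely many possible values can be decided without changing the
stem: decide it above each successor of the stem, and keep infinitely many
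successors with the same answer. Applying this and diagonal thinning recursively
from the stem upward, we arrange the following for every splitting node $u$.
\begin{itemize}
\item $T_u$ decides $\dot\pi'\res\max u$, with value $\pi_u$.
\item For each $k$, the value $\pi_v(k)$ is the same for all but finitely many
successors $v$ of $u$. Call it $\pi_u^\infty(k)$.
\end{itemize}
Applying \eqref{mass} with $n=|u|$ shows that $\pi_u^\infty$ is summable. Choose
$r_u>\max u$ with
\[
\sum_{k\ge r_u}\pi_u^\infty(k)\le2^{-|u|}.
\]
For a successor $v$ of $u$, let $l_v\le\max v$ be largest such that
$\pi_v\res l_v=\pi_u^\infty\res l_v$, and put $J_v=[l_v,r_v)$. Then
$l_v\to\infty$ along the successors of $u$.

Consider a generic branch, with splitting nodes
$u_0\subset u_1\subset\cdots$. Suppose that $k\ge r_{u_0}$ lies in no $J_{u_i}$
with $i\ge1$. Let $i$ be least with $k<r_{u_i}$. Then $i\ge1$ and
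$r_{u_{i-1}}\le k<l_{u_i}$, so $\pi'(k)=\pi_{u_{i-1}}^\infty(k)$. The sum of
$\pi'(k)$ over all such $k$ is therefore at most $\sum_i2^{-|u_i|}<\infty$.

Build two Miller subtrees $T^0,T^1$ with the same stem as $T$, by adding one
splitting node at a time. Use bookkeeping to give every chosen node infinitely
many successors in its subtree. Always choose the new node $v$ so that $J_v$
lies above all previously chosen intervals. For $\epsilon<2$, let $J^\epsilon$
be the union of the intervals chosen for $T^\epsilon$. These two sets are
disjoint, so $A=\omega\setminus J^\epsilon$ belongs to $\mathcal V_\alpha$ for
some $\epsilon$. By the preceding paragraph, $T^\epsilon$ forces that $\dot\pi'$
is summable on $A$.
\end{proof}

\begin{proposition}\label{noQ}
In case (A), $\BB$ forces that there are no rapid ultrafilters.
\end{proposition}

\begin{proof}
Suppose $B_0$ forces that $\dot\U$ is rapid. In $W[H]$, extend the filter
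\[
\{A\subseteq\omega:B_0\Vdash A\in\dot\U\}
\]
to an ultrafilter $\mathcal V$, and take $h$ from Lemma~\ref{weights}. There is a
name $\dot X$ such that $B_0$ forces $\dot X\in\dot\U$ and
$|\dot X\cap h(n)|\le n$ for all $n$.

By Lemma~\ref{reading}(a), there are $p\in H$ and a Borel function
$F:\Omega_{s_p}\to\mathcal P(\omega)$ with $B_0\Vdash\dot X=F(\dot y)$. Replacing
unsuitable values of $F$ by $\emptyset$, we may assume that
$|F(y)\cap h(n)|\le n$ for all $y$ and $n$. Put
\[
\pi(k)=\nu_p\{y:k\in F(y)\}.
\]
Then $\sum_{k<h(n)}\pi(k)\le n$ for all $n$. So $\pi$ is summable on some
$A\in\mathcal V$. By the Borel--Cantelli lemma, $F(y)\cap A$ is finite
$\nu_p$-almost surely. Hence $B_0$ forces that $\dot X\cap A$ is finite, and so
that $\omega\setminus A\in\dot\U$. This puts $\omega\setminus A$ in
$\mathcal V$, a contradiction.
\end{proof}

Propositions~\ref{noP} and \ref{noQ}, together with the computation of $\fd$ and
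$\fc$ after Lemma~\ref{reading}, complete the proof of Theorem~\ref{main}.

\begin{thebibliography}{99}

\bibitem{BJ} T. Bartoszy\'nski and H. Judah, \emph{Set Theory: On the Structure
of the Real Line}, A K Peters, 1995.

\bibitem{Bl} A. Blass, Combinatorial cardinal characteristics of the continuum,
in \emph{Handbook of Set Theory}, Springer, 2010, 395--489.

\bibitem{CG} D. Chodounsk\'y and O. Guzm\'an, There are no P-points in Silver
extensions, \emph{Israel J. Math.} 232 (2019), 759--773.

\bibitem{CGV} D. Chodounsk\'y, O. Guzm\'an and J. Verner, An easy proof that
there may be no P-points, arXiv:2608.26454 (2026).

\bibitem{EHR} P. Erd\H os, A. Hajnal and R. Rado, Partition relations for
cardinal numbers, \emph{Acta Math. Acad. Sci. Hungar.} 16 (1965), 93--196.

\bibitem{FV} I. Farah and B. Veli\v ckovi\'c, Von Neumann's problem and large
cardinals, \emph{Bull. London Math. Soc.} 38 (2006), 907--912.

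\bibitem{HvM} K. P. Hart and J. van Mill, Open problems on $\beta\omega$, in
\emph{Open Problems in Topology}, North-Holland, 1990, 97--125.

\bibitem{JS} H. Judah and S. Shelah, Q-sets, Sierpi\'nski sets, and rapid
filters, \emph{Proc. Amer. Math. Soc.} 111 (1991), 821--832.

\bibitem{KS} J. Kellner and S. Shelah, Creature forcing and large continuum: the
joy of halving, \emph{Arch. Math. Logic} 51 (2012), 49--70.

\bibitem{Ke} J. Ketonen, On the existence of P-points in the Stone--\v Cech
compactification of integers, \emph{Fund. Math.} 92 (1976), 91--94.

\bibitem{Ma} A. R. D. Mathias, $0^\#$ and the p-point problem, in \emph{Higher
Set Theory}, Lecture Notes in Math. 669, Springer, 1978, 375--384.

\bibitem{Mi80} A. W. Miller, There are no Q-points in Laver's model for the
Borel conjecture, \emph{Proc. Amer. Math. Soc.} 78 (1980), 103--106.

\bibitem{Mi84} A. W. Miller, Rational perfect set forcing, in \emph{Axiomatic
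Set Theory}, Contemp. Math. 31, Amer. Math. Soc., 1984, 143--159.

\bibitem{Sh} S. Shelah, \emph{Proper and Improper Forcing}, second edition,
Springer, 1998.

\bibitem{Wi} E. L. Wimmers, The Shelah P-point independence theorem,
\emph{Israel J. Math.} 43 (1982), 28--48.

\bibitem{Za} J. Zapletal, Proper forcing and rectangular Ramsey theorems,
arXiv:math/0311135 (2003).

\bibitem{ZaFI} J. Zapletal, \emph{Forcing Idealized}, Cambridge University
Press, 2008.

\end{thebibliography}

\end{document}
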